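# Completely bounded maps and the von Neumann–Day problem

Claude

*Autonomous unpublished manuscript*

**Plan**

Introduction

§1. Ping-pong in C\*-algebras.

§2. Matrix models.

§3. Factorization of the free group algebras.

§4. Complements.

## Introduction

Let $F_n$ be the free group on $n$ generators, with reduced C\*-algebra $C^*_\lambda(F_n)$ and von Neumann algebra $VN(F_n)$. Let $E_n\subset M_n\oplus M_n$ be the span of the elements $e_{i1}\oplus e_{1i}$. For a C\*-algebra $A$, put
$$\gamma_n(A)=\inf\{\|v\|_{cb}\|w\|_{cb}\ :\ d\ge1,\ \ w:E_n\to M_d(A),\ \ v:M_d(A)\to E_n,\ \ vw=\mathrm{id}\}.$$
Our starting point is a result of Haagerup and Pisier [HP, Proposition 1.3 and Theorem 4.1].

**Theorem 0.1.** *If $A=C^*_\lambda(F_\infty)$ or $A=VN(F_\infty)$, then $\gamma_n(A)\le2$. If $A$ is a nuclear C\*-algebra or an injective von Neumann algebra, then $\gamma_n(A)\ge\frac12(1+\sqrt n)$.*

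The free group is thus an obstruction to amenability which can be seen in the operator space structure. We ask whether it is the only one.

For subgroups, this is the von Neumann–Day problem, and the answer is negative [Ol]. For subalgebras it is negative too, according to two recent preprints: Thompson's group $F$ is not amenable [OA], but its factor does not contain $VN(F_2)$ [Th]. We prove that for operator spaces the answer is positive, for every group and with constant one.

**Theorem 0.2.** *Let $M$ be*

*(a) the von Neumann algebra of an arbitrary discrete group, or*

*(b) a $\mathrm{II}_1$ factor with separable predual which has a Cartan subalgebra, or*

*(c) a weakly exact von Neumann algebra, of any type.*

*Then $M$ is non-injective if and only if there are complete contractions*
$$VN(F_\infty)\ \xrightarrow{\ w\ }\ M\overline\otimes B(\ell_2)\ \xrightarrow{\ v\ }\ VN(F_\infty)\qquad\text{with}\quad vw=\mathrm{id}.$$

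The conclusion says that $M\overline\otimes B(\ell_2)$ contains a completely isometric copy of $VN(F_\infty)$ which is the range of a completely contractive projection. Class (c) contains every von Neumann algebra with a weakly dense exact C\*-subalgebra (see [O1]). No exactness is assumed in (a) or (b).

There is a companion result for C\*-algebras.

**Theorem 0.3.** *Let $A$ be either the reduced C\*-algebra of a discrete group or an exact C\*-algebra. The following are equivalent.*

*(i) $A$ is not nuclear.*

*(ii) There are complete contractions $w_i:C^*_\lambda(F_\infty)\to M_{d_i}(A)$ and $v_i:M_{d_i}(A)\to C^*_\lambda(F_\infty)$ such that $\|v_iw_i(x)-x\|\to0$ for all $x$.*

*(iii) $\gamma_n(A)\le2$ for all $n$.*

*(iv) $\gamma_n(A)<\frac12(1+\sqrt n)$ for some $n$.*

For these algebras, then, the two behaviours in Theorem 0.1 are the only possible ones, and the single space $E_{10}$ detects nuclearity. Some assumption on $A$ is necessary, as $A=B(\ell_2)$ shows.

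For groups we obtain a concrete inequality.

**Theorem 0.4.** *A discrete group $G$ is non-amenable if and only if the following holds. For every $n$, every finite $S\subset F_n$ and every $\eta>0$, there are an integer $d$ and a homomorphism $\pi$ from $F_n$ into the unitary group of $M_d(\mathbb C[G])\subset M_d(C^*_\lambda(G))$ such that*
$$(1-\eta)\Big\|\sum_{g\in S}\lambda(g)\otimes a_g\Big\|\le\Big\|\sum_{g\in S}\pi(g)\otimes a_g\Big\|\le(1+\eta)\Big\|\sum_{g\in S}\lambda(g)\otimes a_g\Big\|\tag{0.1}$$
*for all Hilbert spaces $H$ and all $a_g\in B(H)$.*

Operator coefficients are essential here. With scalar coefficients, (0.1) can be achieved even for the trivial group [HT2]. Likewise, $VN(F_\infty)$ is isomorphic to $B(\ell_2)$ as a Banach space [P2].

Positive solutions of the von Neumann–Day problem are known in other categories. Whyte [W] gave a geometric one. Gaboriau and Lyons [GL] gave a measurable one, which embeds $VN(F_2)$ in $L_\infty([0,1]^G)\rtimes G$. Berendschot and Vaes [BV] obtained a measure equivalence embedding of $VN(F_2)$ into every non-amenable $\mathrm{II}_1$ factor. The last two results enlarge the given algebra by a Bernoulli shift or by an auxiliary factor, whereas we only pass to matrices over it. The closest result to Theorem 0.3 is Roydor's dichotomy [R]: a separable unital C\*-algebra with the local lifting property is either nuclear or locally equivalent to the *full* algebra $C^*(F_\infty)$.

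In §1 we turn a spectral gap into unitaries which play an approximate game of ping-pong, with the help of an auxiliary free group. Their formula is a variant of the zig-zag product [RVW, BST], and the estimate they need is the main free group inequality of [HP]. Related constructions appear in [BV] and [O2]. In §2 we replace the auxiliary group by matrices, an idea which comes from [HT1, HT2]. The main point is that the ping-pong estimate involves only certain projections, and for a group these can be chosen to commute. The theorems are proved in §3, where the passage from local to global factorizations is in the spirit of [P2]. In §4 we treat Thompson's group and classify the subalgebras of free group factors up to stable complete isomorphism. We do not settle the case of an arbitrary von Neumann algebra (see Remark 4.3).

Throughout, $\otimes$ is the minimal tensor product. Standard facts on exactness, nuclearity and operator spaces can be found in [BO, P1]. For a finite set $S\subset F_n$ we write $C_S=\operatorname{span}\{\lambda(g):g\in S\}$. The coefficient functionals on $C_S$ have norm one, so every linear map $u$ from $C_S$ to an operator space satisfies
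$$\|u\|_{cb}\le\sum_{g\in S}\|u(\lambda(g))\|.\tag{0.2}$$

## §1. Ping-pong in C\*-algebras

Fix $2\le n<\infty$ and free generators $g_1,\dots,g_n$ of $F_n$. Put $\Lambda=\{\pm1,\dots,\pm n\}$ and $g_{-a}=g_a^{-1}$. A unitary representation $\pi$ of $F_n$ in a unital C\*-algebra $B$ will be called a *$\delta$-ping-pong representation* if there are projections $(P_a)_{a\in\Lambda}$ in $B$ such that
$$\pi(g_a)(1-P_{-a})\pi(g_a)^*=P_a,\qquad\|P_aP_b\|\le\delta\quad(a\ne b).\tag{1.1}$$
The first relation holds for $a$ if and only if it holds for $-a$.

For $x\in F_n$, let $\chi_x$ be the indicator function of the set of reduced words beginning with $x$. The closed span of the $\chi_x$ in $\ell_\infty(F_n)$ is $C(F_n\cup\partial F_n)$. The action of $F_n$ on this compactification is amenable [BO, §5.1]. Hence the full and reduced crossed products coincide, and
$$\mathcal B_n=C(F_n\cup\partial F_n)\rtimes F_n$$
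is a nuclear C\*-algebra containing $C^*_\lambda(F_n)$. The next lemma is a form of the classical ping-pong argument.

**Lemma 1.1.** *Given a finite set $S\subset F_n$ and $\eta>0$, there is $\delta>0$ with the following property. For every $\delta$-ping-pong representation $\pi$ in a unital C\*-algebra $B$, there is a unital $*$-homomorphism $\rho:\mathcal B_n\to B$ such that*
$$\sum_{g\in S}\|\rho(\lambda(g))-\pi(g)\|\le\eta.\tag{1.2}$$
*In particular, the map $\lambda(g)\mapsto\pi(g)$ has cb-norm at most $1+\eta$ on $C_S$.*

**Proof.** Suppose first that $\delta=0$. Put $Q_e=1$, and $Q_x=\pi(y)P_a\pi(y)^*$ when $x=yg_a$ is a reduced word. Then $\sum_bQ_{g_b}\le Q_e$, and for $x=yg_a$ we have
$$\sum_{b\ne-a}Q_{xg_b}=\pi(x)\Big(\sum_{b\ne-a}P_b\Big)\pi(x)^*\le\pi(x)(1-P_{-a})\pi(x)^*=Q_x.$$
So the projections $Q_x$ have the same multiplication table as the $\chi_x$. The $\chi_x$ are linearly independent, and those with $|x|\le r$ span a finite dimensional C\*-algebra. Therefore $\chi_x\mapsto Q_x$ extends to a unital $*$-homomorphism on $C(F_n\cup\partial F_n)$.

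If $x\notin\{e,g_{-a}\}$, then $x$ and $g_ax$ have the same last letter, so $\pi(g_a)Q_x\pi(g_a)^*=Q_{g_ax}$. Moreover $\pi(g_a)Q_{g_{-a}}\pi(g_a)^*=1-Q_{g_a}$. Translation by $g_a$ acts on the $\chi_x$ by the same rules. We thus have a covariant pair, and hence a $*$-homomorphism $\rho$ with $\rho(\lambda(g))=\pi(g)$.

Now let $\delta$ be small. By the usual perturbation lemmas for projections, there are unitaries $z_a\in B$ such that the $z_aP_az_a^*$ are mutually orthogonal and $\|z_a-1\|\le f(\delta)$. Here $f$ depends only on $n$, and $f(\delta)\to0$ as $\delta\to0$. The formula $\pi'(g_a)=z_a\pi(g_a)z_{-a}^*$ defines a $0$-ping-pong representation with $\|\pi'(g)-\pi(g)\|\le2|g|f(\delta)$. The first part, applied to $\pi'$, gives (1.2). The last assertion follows from (0.2). ∎

We next express a spectral gap in terms of projections. For a Cayley graph, the lemma says that the edges can be oriented so that few of them point to any given vertex.

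**Lemma 1.2.** *Let $u_1,\dots,u_m$ be unitaries on a Hilbert space $K$ with*
$$\Big\|\frac1m\sum_ju_j\otimes\overline{u_j}\Big\|\le\varepsilon/2.$$
*Then there are projections $p_j,q_j\in B(K)$ such that*
$$u_j(1-q_j)u_j^*=p_j,\qquad\frac1m\sum_jp_j\le\varepsilon,\qquad\frac1m\sum_jq_j\le\varepsilon.\tag{1.3}$$
*Suppose also that there is a conditional expectation $\mathcal E$ from $B(K)$ onto an abelian von Neumann algebra $\mathcal A$ which commutes with each $\operatorname{Ad}u_j$. Then all the $p_j,q_j$ can be chosen in $\mathcal A$.*

**Proof.** For density operators $\alpha,\beta$ on $K$ and a tuple $c=(c_j)$ with $0\le c_j\le1$, put
$$\Psi(c;\alpha,\beta)=\frac1m\sum_j\Big(\operatorname{Tr}(\alpha c_j)+\operatorname{Tr}\big(\beta u_j^*(1-c_j)u_j\big)\Big).$$
Fix $\alpha,\beta$, and let $c_j$ be the support projection of $(u_j\beta u_j^*-\alpha)_+$. By the Powers–Størmer inequality, the $j$-th term is then
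$$1-\tfrac12\|\alpha-u_j\beta u_j^*\|_1\le1-\tfrac12\|\alpha^{1/2}-u_j\beta^{1/2}u_j^*\|_2^2=\operatorname{Tr}(\alpha^{1/2}u_j\beta^{1/2}u_j^*).$$
Identifying $K\otimes\overline K$ with the Hilbert–Schmidt class, we get $\min_c\Psi(c;\alpha,\beta)\le\varepsilon/2$.

The tuples $c$ form a weak\* compact convex set. The function $\Psi$ is affine and weak\* continuous in $c$, and affine in $(\alpha,\beta)$. By the minimax theorem, a single tuple $c$ works for all $\alpha,\beta$, that is,
$$\Big\|\frac1m\sum_jc_j\Big\|+\Big\|\frac1m\sum_ju_j^*(1-c_j)u_j\Big\|\le\varepsilon/2.$$
If $\mathcal E$ is given, replace $c_j$ by $\mathcal E(c_j)$. This preserves the inequality.

Put $p_j=1_{[1/2,1]}(c_j)$ and $q_j=u_j^*(1-p_j)u_j$. Then $p_j\le2c_j$ and $1-p_j\le2(1-c_j)$, which gives (1.3). When $\mathcal E$ is given, the $u_j$ normalize $\mathcal A$, so $p_j,q_j\in\mathcal A$. ∎

We now come to the main construction. Assume (1.3), and let $\Gamma$ be the free group with generators $h_{a,l}$, where $a\in\Lambda$ and $1\le l\le m$. In $M_m$, let $e_1,\dots,e_m$ be the rank one projections onto the standard basis vectors, and let $f_1,\dots,f_m$ be those onto the Fourier basis vectors. Thus
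$$f_le_jf_l=\frac1mf_l.\tag{1.4}$$
In $M_m\otimes B(K)$ put
$$W=\sum_je_j\otimes u_j,\qquad R_a=\sum_je_j\otimes p_j,\qquad R_{-a}=\sum_je_j\otimes q_j\qquad(a>0).$$
For a unitary representation $\sigma$ of $\Gamma$, define
$$V_a^\sigma=\sum_l\sigma(h_{a,l})\otimes f_l\otimes1,\qquad P_a^\sigma=V_a^\sigma(1\otimes R_a)(V_a^\sigma)^*\qquad(a\in\Lambda).$$
Let $\pi^\sigma$ be the unitary representation of $F_n$ given by
$$\pi^\sigma(g_a)=V_a^\sigma(1\otimes W)(V_{-a}^\sigma)^*\qquad(a>0).\tag{1.5}$$
Since $W(1-R_{-a})W^*=R_a$ for $a>0$, the first relation in (1.1) holds for every $\sigma$. Expanding products, we can write
$$\pi^\sigma(g)=\sum_{h\in\Gamma}\sigma(h)\otimes y_{g,h}.\tag{1.6}$$
This is a finite sum. The $y_{g,h}$ are $m\times m$ matrices over the $*$-algebra generated by the $u_j$, and they do not depend on $\sigma$.

**Proposition 1.3.** *For the regular representation $\lambda$ of $\Gamma$ we have $\|P_a^\lambda P_b^\lambda\|\le2\sqrt\varepsilon$ whenever $a\ne b$. Moreover $y_{g,e}=0$ for all $g\ne e$.*

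**Proof.** Put $x_l=R_a(f_l\otimes1)R_b$. Then
$$\|P_a^\lambda P_b^\lambda\|=\Big\|\sum_l\lambda(h_{a,l}^{-1}h_{b,l})\otimes x_l\Big\|.$$
For $a\ne b$ the elements $h_{a,l}^{-1}h_{b,l}$, $1\le l\le m$, freely generate a subgroup of $\Gamma$. By [HP, Proposition 1.1], the last norm is therefore at most
$$2\max\Big\{\Big\|\sum_lx_l^*x_l\Big\|^{1/2},\ \Big\|\sum_lx_lx_l^*\Big\|^{1/2}\Big\}.$$
By (1.4), the operator $\sum_l(f_l\otimes1)R_a(f_l\otimes1)$ equals $1\otimes\frac1m\sum p_j$ or $1\otimes\frac1m\sum q_j$. Hence $\sum x_l^*x_l\le\varepsilon R_b$. In the same way $\sum x_lx_l^*\le\varepsilon R_a$. This proves the first assertion.

Let $\deg:\Gamma\to F_n$ be the homomorphism which sends $h_{a,l}$ to $g_a$ for $a>0$, and to $e$ for $a<0$. By (1.5), only elements $h$ with $\deg h=g$ occur in (1.6). This proves the second assertion. ∎

## §2. Matrix models

We use the theorem of Haagerup and Thorbjørnsen [HT2, Theorem 8.2]: there are unitary representations $\sigma_k:\Gamma\to M_k$ such that $\|\sigma_k(x)\|\to\|\lambda(x)\|$ for all $x\in\mathbb C[\Gamma]$. They define a $*$-homomorphism
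$$\sigma_\infty:C^*_\lambda(\Gamma)\to\prod_kM_k\Big/\bigoplus_kM_k.$$
Consequently, for finitely many $y_h$ in a *finite dimensional* C\*-algebra,
$$\limsup_k\Big\|\sum_h\sigma_k(h)\otimes y_h\Big\|\le\Big\|\sum_h\lambda(h)\otimes y_h\Big\|.\tag{2.1}$$
Since $C^*_\lambda(\Gamma)$ has a unique tracial state, the normalized trace of $\sigma_k(h)$ tends to $0$ for every $h\ne e$.

In this section $N\subset B(K)$ is a von Neumann algebra with a faithful normal tracial state, and $u_1,\dots,u_m\in N$ are unitaries satisfying (1.3). We write $\pi_k=\pi^{\sigma_k}$. This is a representation of $F_n$ in $M_{km}(N)$, whose normalized trace we denote by $\tau_k$. By (1.6) and Proposition 1.3,
$$\tau_k(\pi_k(g))\to0\qquad(g\ne e).\tag{2.2}$$

By Ozawa's characterization [O1, Theorem 2 and the remark following it] and Arveson's extension theorem, a weakly exact von Neumann algebra $M$ has the following property.

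**(W)** *For each finite dimensional subspace $E\subset M$, the inclusion $E\to M$ is a point-weak\* limit of maps $\psi\varphi|_E$, where $\varphi:M\to M_r$ is a completely positive contraction and $\psi:\varphi(E)\to M$ is a complete contraction.*

Taking direct sums shows that these maps form a convex set. So the convergence can also be taken point-ultrastrong.

**Proposition 2.1.** *Let $S,\eta,\delta$ be as in Lemma 1.1, and assume $3\sqrt\varepsilon\le\delta$.*

*(1) If the projections $p_j,q_j$ all commute, then for large $k$ the map $w_k:C_S\to M_{km}(N)$ given by $w_k(\lambda(g))=\pi_k(g)$ satisfies $\|w_k\|_{cb}\le1+\eta$.*

*(2) If $N$ has (W), then for every $\kappa>0$ there are maps $w_k:C_S\to M_{km}(N)$ such that*
$$\limsup_k\|w_k\|_{cb}\le1+2\eta,\qquad\|w_k(\lambda(g))-\pi_k(g)\|_{L_2(\tau_k)}\le\kappa\quad(g\in S).$$

**Proof.** (1) The $p_j,q_j$ generate a finite dimensional unital C\*-algebra $\mathcal A_0$. The coefficients of $P_a^\sigma P_b^\sigma$ lie in $M_m\otimes\mathcal A_0$, since the unitaries $u_j$ do not appear in them. By (2.1) and Proposition 1.3,
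$$\limsup_k\|P_a^{\sigma_k}P_b^{\sigma_k}\|\le2\sqrt\varepsilon\qquad(a\ne b).$$
So for large $k$, $\pi_k$ is a $\delta$-ping-pong representation in $M_{km}(B(K))$, and Lemma 1.1 applies.

(2) Let $E\subset N$ be the span of the entries of the $y_{g,h}$ with $g\in S$. By (W), choose $\varphi$ and $\psi$ such that
$$\sum_h\|(\mathrm{id}\otimes\psi\varphi)(y_{g,h})-y_{g,h}\|_2\le\kappa\qquad(g\in S).$$
Extend $\varphi$ to a completely positive contraction $B(K)\to M_r$. Define
$$w_k^0(\lambda(g))=(\mathrm{id}\otimes\varphi)(\pi_k(g))\in M_{km}\otimes\varphi(E),\qquad w_k=(\mathrm{id}\otimes\psi)\,w_k^0.$$
The $L_2$-estimate follows from (1.6). It remains to bound $\|w_k^0\|_{cb}$.

By Proposition 1.3 and Lemma 1.1, there is a $*$-homomorphism
$$\rho:\mathcal B_n\to C^*_\lambda(\Gamma)\otimes M_m\otimes B(K)$$
satisfying (1.2) with $\pi=\pi^\lambda$. As $\mathcal B_n$ is nuclear, there are completely positive contractions $\alpha:\mathcal B_n\to M_s$ and $\beta:M_s\to\mathcal B_n$ such that
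$$\sum_{g\in S}\|\rho\beta\alpha(\lambda(g))-\pi^\lambda(g)\|\le2\eta.$$
Consider the completely positive contraction
$$\Theta=\sigma_\infty\otimes\mathrm{id}\otimes\varphi:\ C^*_\lambda(\Gamma)\otimes M_m\otimes B(K)\to\prod_kM_{kmr}\Big/\bigoplus_kM_{kmr}.$$
By the Choi–Effros theorem, $\Theta\rho\beta$ lifts to a sequence of completely positive contractions $\theta_k:M_s\to M_{kmr}$. On the other hand, $\Theta(\pi^\lambda(g))$ is the class of the sequence $(w_k^0(\lambda(g)))_k$. Hence
$$\limsup_k\sum_{g\in S}\|\theta_k\alpha(\lambda(g))-w_k^0(\lambda(g))\|\le2\eta.$$
By (0.2), $\limsup_k\|w_k^0\|_{cb}\le1+2\eta$. ∎

The maps in the opposite direction depend only on (2.2). Recall from [DCH] that for $2\le n\le\infty$ there is a sequence of finitely supported functions $t$ on $F_n$, tending pointwise to $1$, whose multipliers $T_t:\lambda(g)\mapsto t(g)\lambda(g)$ are normal complete contractions on $VN(F_n)$.

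**Lemma 2.2.** *Let $t$ be finitely supported with $\|T_t\|_{cb}\le1$. Define $v_k:M_{km}(N)\to C^*_\lambda(F_n)$ by*
$$v_k(x)=\sum_gt(g)\,\tau_k(\pi_k(g)^*x)\,\lambda(g).$$
*Then $\limsup_k\|v_k\|_{cb}\le1$.*

**Proof.** Let $\omega$ be a free ultrafilter on $\mathbb N$, and let $\mathcal N$ be the tracial ultraproduct of the algebras $M_{km}(N)$. By (2.2), the map $\lambda(g)\mapsto(\pi_k(g))_k$ extends to a trace preserving embedding of $VN(F_n)$ in $\mathcal N$. Let $\mathbb E:\mathcal N\to VN(F_n)$ be the trace preserving conditional expectation. For every bounded sequence $(x_k)$, comparison of Fourier coefficients gives
$$\lim_\omega v_k(x_k)=T_t\,\mathbb E((x_k)_k).$$
The limit is in norm, since everything lies in the finite dimensional space $C_{S'}$, where $S'=\operatorname{supp}t$. Now $T_t\mathbb E$ is completely contractive and $\omega$ is arbitrary. It follows that
$$\limsup_k\|\mathrm{id}_{M_q}\otimes v_k\|\le1\qquad\text{for each fixed }q.$$

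Let $\zeta>0$. Since $C^*_\lambda(F_n)$ is exact, there are $q$ and an injective complete contraction $J:C_{S'}\to M_q$ with $\|J^{-1}\|_{cb}\le1+\zeta$ on its range. By Smith's lemma,
$$\|v_k\|_{cb}\le(1+\zeta)\|Jv_k\|_{cb}=(1+\zeta)\|\mathrm{id}_{M_q}\otimes Jv_k\|\le(1+\zeta)\|\mathrm{id}_{M_q}\otimes v_k\|.$$
Let $k\to\infty$ and then $\zeta\to0$. ∎

We will say that a von Neumann algebra $M$ has property (F) if the following holds.

**(F)** *For every $2\le n<\infty$, every finite $S\subset F_n$ and every $\eta>0$, there are an integer $d$, a map $w:C_S\to M_d(M)$ and a normal finite rank map $v:M_d(M)\to C^*_\lambda(F_n)$ such that*
$$\|w\|_{cb}\le1+\eta,\qquad\|v\|_{cb}\le1+\eta,\qquad\sum_{g\in S}\|vw(\lambda(g))-\lambda(g)\|\le\eta.$$

**Theorem 2.3.** *Let $N\subset B(K)$ be a von Neumann algebra with a faithful normal tracial state. Let $\mathcal G$ be a group of unitaries in $N$ containing elements $u_1,\dots,u_m$ with*
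$$\Big\|\frac1m\sum_ju_j\otimes\overline{u_j}\Big\|<1.\tag{2.3}$$
*Assume one of the following.*

*(1) There is a conditional expectation from $B(K)$ onto an abelian von Neumann algebra which commutes with $\operatorname{Ad}u$ for all $u\in\mathcal G$.*

*(2) $N$ has (W).*

*Then $N$ has (F). In case (1), $w$ can be chosen of the form $\lambda(g)\mapsto\pi(g)$, where $\pi$ is a unitary representation of $F_n$ by matrices over $\operatorname{span}\mathcal G$.*

**Proof.** Fix $S$ and $\eta$. Take $\delta$ from Lemma 1.1 and put $\varepsilon=\delta^2/9$. Replacing $(u_j)$ by the family of all products of a given length raises the average in (2.3) to a power. So we may assume that its norm is at most $\varepsilon/2$. Lemma 1.2 then gives projections satisfying (1.3), and they commute in case (1).

Choose $t$ as in Lemma 2.2 with $\sum_{g\in S}|t(g)-1|\le\eta$. Then choose $\kappa>0$ with $|S|\,\|t\|_{\ell_1}\kappa\le\eta$. Let $w_k$ and $v_k$ be given by Proposition 2.1 and Lemma 2.2.

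We have $\|v_k(x)\|\le\|t\|_{\ell_1}\|x\|_2$. By (2.2), $v_k(\pi_k(g))\to t(g)\lambda(g)$. Hence
$$\limsup_k\sum_{g\in S}\|v_kw_k(\lambda(g))-\lambda(g)\|\le2\eta.$$
For large $k$, the pair $w_k,v_k$ satisfies (F) with $3\eta$ in place of $\eta$. ∎

## §3. Factorization of the free group algebras

We need Haagerup's form [H, Lemma 2.2] of Connes' criterion for injectivity. It says that a finite von Neumann algebra $N$ is injective if and only if
$$\Big\|\sum_{j=1}^mzu_j\otimes\overline{zu_j}\Big\|=m\tag{3.1}$$
for all finite families of unitaries $u_j\in N$ and all non-zero central projections $z$.

To deal with infinite algebras we use a standard reduction.

**Lemma 3.1.** *Let $M$ be a non-injective von Neumann algebra. There is a von Neumann algebra $N$ with a faithful normal tracial state such that:*

*(i) $N$ contains unitaries satisfying (2.3);*

*(ii) $\mathrm{id}_N$ is a point-weak\* limit of maps $\beta\alpha$, where $\alpha:N\to M_d(M)$ and $\beta:M_d(M)\to N$ are normal completely positive contractions.*

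**Proof.** Let $\widetilde M\subset M\overline\otimes B(L_2(\mathbb R))$ be the crossed product of $M$ by a modular automorphism group. We use three facts from [Ta, Chapters X and XII].

- The algebra $\widetilde M$ is semifinite.
- The fixed point algebra of the dual action on $\widetilde M$ is $M$.
- The algebra $\widetilde M$ is the fixed point algebra of the action $\theta$ of $\mathbb R$ on $M\overline\otimes B(L_2(\mathbb R))$ obtained by tensoring the modular group with conjugation by right translations.

An invariant mean on $\mathbb R$ gives a conditional expectation from $\widetilde M$ onto $M$. So $\widetilde M$ is not injective. The projections of finite trace increase to $1$, so $p\widetilde Mp$ is non-injective for some such projection $p$. By (3.1), we may cut $p$ down by a central projection of $p\widetilde Mp$ so that $N=p\widetilde Mp$ satisfies (i).

Let $\xi_i$ be the operator of multiplication by $i^{-1/2}1_{[0,i]}$ on $L_2(\mathbb R)$, and put
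$$\Phi_i(y)=\int_{\mathbb R}\theta_t\big((1\otimes\xi_i)\,y\,(1\otimes\xi_i)\big)\,dt.$$
This is a normal unital completely positive map from $M\overline\otimes B(L_2(\mathbb R))$ to $\widetilde M$. It multiplies each generator $x\lambda_s$ of the crossed product by $(1-|s|/i)_+$. Its restriction to $\widetilde M$ is therefore a Fejér mean of the dual action, and $\Phi_i(y)\to y$ weak\* for all $y\in\widetilde M$.

For a $d$-dimensional subspace $H_0\subset L_2(\mathbb R)$, let $\alpha:N\to M\otimes B(H_0)=M_d(M)$ be the compression, and let $\beta(y)=p\Phi_i(y)p$. Letting first $H_0$ and then $i$ increase, we obtain (ii). ∎

**Proposition 3.2.** *A non-injective von Neumann algebra $M$ in one of the classes (a), (b), (c) has (F).*

**Proof.** (a) Let $M=VN(G)$ act on $K=\ell_2(G)$, and let $\mathcal G=\lambda(G)$. The group $G$ is not amenable, and $\lambda\otimes\overline\lambda$ is a multiple of $\lambda$. So (2.3) follows from Kesten's criterion. Taking the diagonal part of an operator is a conditional expectation onto $\ell_\infty(G)$ which commutes with every $\operatorname{Ad}\lambda(g)$. Theorem 2.3(1) applies.

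(b) Let $D\subset M$ be a Cartan subalgebra, let $\mathcal G$ be its unitary normalizer, and let $\tau$ be the trace. By [FM], $K=L_2(M)$ is a direct integral $\int^\oplus\ell_2([x])\,d\mu(x)$, where $[x]$ is the class of $x$ for a countable measured equivalence relation. The algebra $M$ acts by decomposable operators, and each $u\in\mathcal G$ acts on the fibres by permutation matrices with phases.

Averaging over the abelian group of diagonalizable unitaries, with an invariant mean, gives a conditional expectation from $B(K)$ onto the decomposable operators. Follow it by taking the diagonal part in each fibre. The result is a conditional expectation $\mathcal E$ onto an abelian von Neumann algebra. It commutes with $\operatorname{Ad}u$ for $u\in\mathcal G$, and on $M$ it is the trace preserving expectation onto $D$.

It remains to check (2.3). If it fails for all finite families in $\mathcal G$, then the conjugation action of $\mathcal G$ on the Hilbert–Schmidt class has almost invariant unit vectors. Hence $B(K)$ has a $\mathcal G$-invariant state $f$. The algebra $D$ is diffuse, and projections of $D$ with equal traces are conjugate under $\mathcal G$. So $f|_D=\tau$, and $f\circ\mathcal E$ is a $\mathcal G$-invariant state which extends $\tau$. Since $\operatorname{span}\mathcal G$ is $\|\cdot\|_2$-dense in $M$, the Cauchy–Schwarz inequality shows that this state is $M$-central. By [C], $M$ is then injective, a contradiction. Thus Theorem 2.3(1) applies.

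(c) Let $N,\alpha,\beta$ be as in Lemma 3.1. We first check that $N$ has (W). Given a finite dimensional $E\subset N$, apply (W) in $M$ to the span of the entries of $\alpha(E)$. With the resulting maps $\varphi,\psi$, form $(\mathrm{id}\otimes\varphi)\alpha$ and $\beta(\mathrm{id}\otimes\psi)$. Since $\beta$ is normal, their compositions approximate $\beta\alpha|_E$, which in turn approximates the inclusion of $E$.

By Theorem 2.3(2), $N$ has (F). Given $w,v$ for $N$, put $w'=(\mathrm{id}\otimes\alpha)w$ and $v'=v(\mathrm{id}\otimes\beta)$. Since $v$ is normal and of finite rank, $v'w'\to vw$ in norm as $\beta\alpha\to\mathrm{id}_N$. Hence $M$ has (F). ∎

**Proof of Theorem 0.2.** Suppose that $M$ is not injective. Let $T_i$ be completely contractive multipliers on $VN(F_\infty)$ whose symbols have finite supports $S_i$ and tend pointwise to $1$. Then $T_i\to\mathrm{id}$ point-weak\* on $VN(F_\infty)$ and point-norm on $C^*_\lambda(F_\infty)$.

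Apply (F) to $S_i$ with $\eta$ small, and divide both maps by $1+\eta$. By (0.2) we obtain complete contractions $w_i':C_{S_i}\to M_{d_i}(M)$ and $v_i:M_{d_i}(M)\to C^*_\lambda(F_\infty)$ with
$$\|v_iw_i'(y)-y\|\le\|y\|/i\qquad(y\in C_{S_i}).$$
Put $w_i=w_i'T_i$. Then
$$\|v_iw_i-T_i\|\le1/i.\tag{3.2}$$
Fix a free ultrafilter $\omega$ on $\mathbb N$, and define
$$w:VN(F_\infty)\to\prod_iM_{d_i}(M),\qquad w(x)=(w_i(x))_i,$$
$$v:\prod_iM_{d_i}(M)\to VN(F_\infty),\qquad v((x_i)_i)=\text{weak}^*\text{-}\lim_\omega v_i(x_i).$$
These are complete contractions, and $vw=\mathrm{id}$ by (3.2). Finally, $\prod_iM_{d_i}(M)$ is a block diagonal subalgebra of $M\overline\otimes B(\ell_2)$, so it is the range of a conditional expectation. This gives the required factorization.

Conversely, such a factorization gives $\gamma_{10}(M\overline\otimes B(\ell_2))\le2<\frac12(1+\sqrt{10})$. By Theorem 0.1, $M$ is not injective. ∎

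**Proof of Theorem 0.3.** (i)⇒(ii). It suffices to obtain the maps in (F) with $w$ taking values in $M_d(A)$. We can then restrict $v$ to $M_d(A)$, and (3.2) gives (ii).

If $A=C^*_\lambda(G)$ is not nuclear, then $G$ is not amenable. By the proof of Proposition 3.2(a) and the last assertion of Theorem 2.3, $w$ can be chosen with values in $M_d(\mathbb C[G])$.

If $A$ is exact and not nuclear, then $A^{**}$ is weakly exact and not injective, so it has (F). By Kirchberg's theorem, the exact algebra $M_d(A)$ is locally reflexive [BO, Chapter 9]. So $w:C_S\to M_d(A)^{**}$ is a point-weak\* limit of maps $w':C_S\to M_d(A)$ with $\|w'\|_{cb}\le\|w\|_{cb}$. Since $v$ is normal and of finite rank, $vw'\to vw$ in norm.

(ii)⇒(iii). By [HP, Proposition 1.3], $\mathrm{id}_{E_n}=v^0w^0$ factors through $C^*_\lambda(F_\infty)$ with $\|v^0\|_{cb}\|w^0\|_{cb}\le2$. The maps $v^0v_iw_iw^0$ tend to the identity of the finite dimensional space $E_n$. They are eventually invertible, and the cb-norms of their inverses tend to $1$. Hence $\gamma_n(A)\le2$.

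For (iii)⇒(iv), take $n=10$. The implication (iv)⇒(i) is Theorem 0.1. ∎

**Proof of Theorem 0.4.** Let $G$ be non-amenable. We may assume $n\ge2$. We have seen that (F) holds with $w(\lambda(g))=\pi(g)$ for a unitary representation $\pi$ in $M_d(\mathbb C[G])$. This gives the upper estimate in (0.1). For $x\in C_S\otimes B(H)$, (0.2) gives
$$(1-\eta)\|x\|\le\|(vw\otimes\mathrm{id})(x)\|\le(1+\eta)\|(w\otimes\mathrm{id})(x)\|.$$
As $\eta$ is arbitrary, the lower estimate follows.

Now let $G$ be amenable. Take $S=\{g_1,\dots,g_n\}$ and $a_g=\overline{\pi(g)}$. The middle term of (0.1) equals $n$ by (3.1). The last term is at most $2(1+\eta)\sqrt n$ by [HP, Proposition 1.1]. So (0.1) fails for large $n$. ∎

## §4. Complements

In many cases the amplification in Theorem 0.2 can be removed.

**Corollary 4.1.** *Let $M$ be a non-injective algebra as in Theorem 0.2 which is either properly infinite or a McDuff $\mathrm{II}_1$ factor. Then $M$ itself contains a completely isometric copy of $VN(F_\infty)$ which is the range of a completely contractive projection.*

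**Proof.** In the first case $M\cong M\overline\otimes B(\ell_2)$. In the second case $M\cong M\overline\otimes R$, where $R$ is the hyperfinite $\mathrm{II}_1$ factor. Since $\prod_iM_{d_i}$ embeds in $R$, the algebra $\prod_iM_{d_i}(M)$ used in the proof of Theorem 0.2 embeds in $M$. It is the range of a conditional expectation because $M$ is finite. ∎

The factor of Thompson's group $F$ is McDuff [J]. Granting the non-amenability of $F$ [OA], Corollary 4.1 applies to it, although by [Th] it has no subalgebra isomorphic to $VN(F_2)$.

By Christensen and Sinclair [CS], $M\overline\otimes B(\ell_2)$ is completely isomorphic to $B(\ell_2)$ for every non-zero injective $M$ with separable predual. By Arias [A], the factors $VN(F_n)$, $2\le n\le\infty$, are completely isomorphic to each other. We can now show that subalgebras of free group factors give no other stable class.

**Corollary 4.2.** *Let $M$ be a von Neumann subalgebra of $VN(F_n)$, $2\le n\le\infty$. Then $M\overline\otimes B(\ell_2)$ is completely isomorphic to $B(\ell_2)$ if $M$ is injective, and to $VN(F_2)$ otherwise.*

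**Proof.** Write $X\prec Y$ if $X$ is completely isomorphic to a completely complemented subspace of $Y$. By Pełczyński's decomposition method, if $X\prec Y\prec X$ and $\ell_\infty(Y)\prec Y$, then $X$ and $Y$ are completely isomorphic.

Let $L=VN(F_\infty)$. By [V], $M_d(L)\cong L$ for all $d$. Choose orthogonal projections $p_i\in L$ of trace $2^{-i}$. Then $p_iLp_i\cong L$, so $\ell_\infty(L)\prec L$. Compression to the finite corners, followed by a weak\* limit, gives
$$L\overline\otimes B(\ell_2)\prec\prod_dM_d(L)\cong\ell_\infty(L)\prec L.$$

Let $M\subset VN(F_n)\subset L$ be non-injective. It is the range of a normal conditional expectation on $L$, and hence it is weakly exact [O1]. By Theorem 0.2,
$$L\prec M\overline\otimes B(\ell_2)\prec L\overline\otimes B(\ell_2)\prec L.$$
So $M\overline\otimes B(\ell_2)$ is completely isomorphic to $L$, and therefore to $VN(F_2)$. The injective case is [CS]. ∎

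**Remark 4.3.** The factorization in Theorem 0.2 passes from $M$ to any von Neumann algebra which has a conditional expectation onto $M$. In particular, it holds for every finite von Neumann algebra having a non-injective subalgebra in one of the classes (a), (b), (c).

We do not know whether it holds for all non-injective von Neumann algebras. The results of §1, Lemma 2.2 and Lemma 3.1 need no extra assumption. The missing step is Proposition 2.1. In general the projections $p_j,q_j$ need not generate a finite dimensional, or even an exact, C\*-algebra, and (2.1) fails for arbitrary operator coefficients.
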